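# The Correlation Energy of the High-Density Electron Gas to Order $r_s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ground state energy of three-dimensional jellium in the thermodynamic limit up to an error $O(r_s^{1+\delta})$ per electron. Beyond the Gell-Mann–Brueckner terms, this gives the coefficients of $r_s\log r_s$ and of $r_s$. The latter is the sum of the ring, exchange-ring and third-order contributions of Carr and Maradudin. The same expansion holds on large tori. The proof bounds the partition function from above at complex coupling and obtains the opposite inequality from subharmonicity.

## 1 Introduction

At high density, the correlation energy per electron of jellium is expected to behave as
$$\epsilon_c=A\log r_s+B+Cr_s\log r_s+Dr_s+\dots\tag{1.1}$$
Gell-Mann and Brueckner [GB] found the first two terms by summing ring diagrams. The next two go back to DuBois [Du] and Carr and Maradudin [CM], with later work in [EHTY, LG]. Marques, Pires and Pittalis [MPP] recently recomputed the three classes of diagrams that are believed to make up $D$. They corrected the accepted value and left open whether these classes exhaust $D$.

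On the rigorous side, Lieb and Narnhofer [LN] constructed the thermodynamic limit, and Graf and Solovej [GS] derived the kinetic and exchange energies. The correlation energy was first reached in the mean-field regime on a fixed torus, for regular potentials [BNPSS]. Christiansen, Hainzl and Nam [CHN1, CHN2] treated the Coulomb potential. For the coupling $k_F^{-\beta}$ with $11/12<\beta\le1$, they bounded the correlation energy from below by a bosonic and an exchange term, with error $O(k_F^{5/6+4(1-\beta)+\epsilon})$. A matching upper bound holds for $\beta=1$.

In the thermodynamic limit, [BLPS] gives an upper bound for smooth potentials. Chen, Ma and Zhao [CMZ] proved $\epsilon_c=A\log r_s+B+o(1)$ for jellium, without a rate.

**Present work.** We prove all four terms of (1.1), with a power-saving remainder. We use neither bosonization nor a correlated trial state.

### 1.1 Main Result

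We consider fermions with $\nu$ spin states and kinetic energy $-\Delta$, in a neutralizing background. The pair potential is $g/(4\pi|x|)$, with Fourier transform $gv_k$, where $v_k=|k|^{-2}$. The density is $\rho=\nu/6\pi^2$, so the Fermi ball $B$ is the unit ball.

Let $e(g)$ be the ground state energy per volume in the limit of neutral Dirichlet cubes. This limit exists by [LN]; see also [CMZ, Prop. A.1]. The energy per electron in Hartree units is $k_F^2e(g)/2\rho$, where $g=8\pi/k_F$ and $k_F=(9\pi/2\nu)^{1/3}/r_s$.

Write $\int_k=(2\pi)^{-3}\int d^3k$, $\mathbf k=(k,\omega)$ and $\int_{\mathbf k}=\int_k\int\frac{d\omega}{2\pi}$. Put
$$\varepsilon(p)=p^2-1,\quad\lambda_{k,p}=\varepsilon(p)-\varepsilon(p-k),\quad f_p=(\lambda_{k,p}+i\omega)^{-1},\quad\mathsf n_p=1_B(p-k)-1_B(p).$$
The polarization and its exchange correction are
$$\Pi(\mathbf k)=\nu\int_p\mathsf n_pf_p,\qquad\Xi(\mathbf k)=\frac\nu2\int_p\int_rv_{p-r}\,\mathsf n_p\mathsf n_r(f_p-f_r)^2.\tag{1.2}$$
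With $\mathsf F(x)=\log(1+x)-x$, set
$$e_{\rm ring}(g)=\frac12\int_{\mathbf k}\Big[\mathsf F(gv\Pi)+\frac{g^3v^2\,\Pi\,\Xi}{1+gv\Pi}\Big].$$

Section 5 defines three constants by absolutely convergent integrals, (5.2) and (5.3). They are the second-order exchange energy $e_{2x}$, the third-order diagrams with one fermion loop $e_{3x}$, and the third-order diagram with two triangles $e_\triangle$. Let
$$e_{\rm app}(g)=\frac{\nu}{10\pi^2}-\frac{\nu g}{32\pi^4}+e_{\rm ring}(g)+g^2e_{2x}+g^3(e_{3x}+e_\triangle).$$

**Theorem 1.1 (Energy to third order).** *There is $\delta>0$ such that $e(g)=e_{\rm app}(g)+O(g^{3+\delta})$ as $g\to0$. Moreover,*
$$e(g)=\frac{\nu}{10\pi^2}-\frac{\nu g}{32\pi^4}+g^2(c_1\log g+c_2)+g^3(c_3\log g+c_4)+O(g^{3+\delta}),$$
*with the constants given in (5.5).*

Let $E_L$ be the ground state energy on the torus of side $L$, with the zero mode of the potential removed and $N=\nu|B\cap\frac{2\pi}L\mathbb Z^3|$ particles.

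**Theorem 1.2 (Large tori).** *There are $A_0,\delta>0$ such that, for every $A\ge A_0$,*
$$E_L/L^3=e_{\rm app}(g)+O(g^{3+\delta})\qquad\text{uniformly for }g^{-A_0}\le L\le g^{-A}.$$

We add three remarks.

**1.** For $\nu=2$ this is (1.1) with remainder $O(r_s^{1+\delta})$. The integrals for $c_3$ are known in closed form [LG, MPP] and give
$$C=\Big(\frac4{9\pi}\Big)^{1/3}\Big[\frac{\pi^2-6}{24\pi^3}+\frac{\pi^2-12\log2}{4\pi^3}\Big].$$
The constant $c_4$ is the sum of the three classes considered in [MPP], so these classes do exhaust $D$. The numerical value reported there, which we have not recomputed, is $D=-0.0077880(9)$ Ha.

**2.** The Coulomb Hamiltonian of [CHN2] corresponds to $\nu=1$, $L=2\pi k_F$ and $g=k_F^{-1-\beta}$. For $-1<\beta\le-1+1/A_0$, Theorem 1.2 gives its ground state energy from both sides, with error $O(k_F^{2-3\beta-\delta'})$. This includes the terms $k_F^{2-3\beta}\log k_F$ and $k_F^{2-3\beta}$ that follow the bosonic and second-order exchange terms.

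**3.** We do not treat the remaining values of $\beta$, where the momentum lattice is coarse. We also do not reach the remainder $O(r_s^2\log^2r_s)$ predicted in [MPP].

### 1.2 Outline of the Proof

A Hubbard–Stratonovich transformation writes the partition function $Z$ as an oscillatory Gaussian average of free traces $\mathcal Z(\phi)$. We bound $\log|Z|$ by a variational formula with complex drifts. It adapts the formula of Boué and Dupuis [BD], whose use in field theory is due to Barashkov and Gubinelli [BG]. The field splits into a typical part, which we choose, and an arbitrary real part $\psi$ with a quadratic cost.

For the typical part we block-diagonalize the one-body evolution. The method is that of Friedrichs [F], with smoothness estimates in the spirit of Kato [K] and the splitting of the self-energy used in [LS]. In the new frame $i\psi$ is almost anti-Hermitian, so large fields need no separate treatment.

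The resulting bound is accurate to all orders and holds for couplings in a complex sector. Since $\log|Z|$ is subharmonic, the bound is then almost an equality.

**Organization of the paper.** Section 2 introduces the regularized gas and the variational inequality. Section 3 contains the normal form, and Section 4 the two energy bounds. Section 5 evaluates the loops, and Section 6 concludes the proof.

## 2 The Regularized Gas

We work on the torus with $\Omega=L^3$ and $g^{-A_0}\le L\le g^{-A}$. Put
$$\eta=g^{11/10},\qquad m_0=g^{21/20},\qquad m=g^{17/20},\qquad K=\Omega^{30}.$$
We regularize the potential and the dispersion as follows.

- Let $u_k=1$ for $0<|k|\le m_0$, and $u_k=\min(gv_k,g^{-7/10})$ for $m_0<|k|\le K$. Otherwise $u_k=0$. Thus $u_k=gv_k$ for $m\le|k|\le K$.
- Let $h=\pm\max(|\varepsilon|,\eta)$, with the minus sign on $B$.

Write $P=1_B$. Let $n_p=c_p^*c_p$ outside $B$ and $n_p=c_pc_p^*$ inside, and set
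$$\mathcal K_h=\sum_p|h(p)|n_p,\qquad\mathcal W=\frac1{2\Omega}\sum_ku_k\rho_k^*\rho_k,\qquad\rho_k=\sum_je^{-ikx_j}.$$
Until Section 5, $\Pi$ is formed with $h$ in place of $\varepsilon$. We put
$$W=\frac u{1+u\Pi},\qquad\bar W=\min\Big(u,1+\frac{\omega^2}{k^2}\Big),\qquad\tilde w=\min(1,gv_k).$$

**Conventions.** We write $\langle p\rangle=\max(1,|p|)$, and $c$ denotes small positive constants. The relation $X\prec Y$ means $X\le C_\epsilon g^{-\epsilon}Y$ for every $\epsilon>0$. For random quantities it is to hold outside an event of probability $O(g^M)$, for every $M$.

Lattice sums are written as integrals. All denominators are at least $\eta$ and all integrands are piecewise Lipschitz. On each dyadic shell the error is therefore at most $g^{-C}/L$ times the bound that we prove, with an absolute $C$. This fixes $A_0$.

Banach-valued Gaussian polynomials of bounded degree have equivalent moments of all orders [PG]. For them, $\prec$ in probability and in mean square are equivalent. If they form a stationary field with a polynomial Hölder bound, a mean-square bound at one point implies the same $\prec$ bound for the supremum.

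Let $L_k=(B+k)\setminus B$. For $|k|\le3$, the part of $L_k$ where $\lambda_{k,p}\le x$ has volume $O(x^2/|k|)$. Hence, for $\alpha<2$,
$$\int_{L_k}\lambda^{-\alpha}\lesssim|k|^{1-\alpha},\qquad\int_{L_k}|\lambda+i\omega|^{-2}\lesssim\frac1{|k|}\log\Big(1+\frac{k^2}{\omega^2}\Big).\tag{2.1}$$
For $|k|\ge3$ we have $\lambda\asymp k^2$. Also $\Pi\asymp k^2/(k^2+\omega^2)$ for $m_0\le|k|\le1$. Consequently $W\lesssim\bar W$, $\Pi\bar W\lesssim1$ and $u-W\lesssim u\tilde w$.

**Loops.** Let $\mathcal V=i\phi$, with $\phi$ periodic in the time $\tau\in[0,\mathsf T]$. Write $\mathcal V_{\pm\pm}$ for its blocks, where $-$ refers to $P$. Define
$$F(\phi)=-\int\operatorname{tr}(\mathcal V_{--}+\mathcal V_{-+}z),\qquad\dot z+[h,z]=-\mathcal V_{+-}-\mathcal V_{++}z+z\mathcal V_{--}+z\mathcal V_{-+}z,\tag{2.2}$$
first for small $\phi$ and then by analytic continuation. This is the logarithm of the Floquet multiplier that continues the Fermi state.

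With $\mathsf V=\mathsf T\Omega$, the Taylor terms of $F$ are
$$F_n=\mathsf V\frac{(-i)^n}{n!}\sum\mathcal L_n(\mathbf k_1,\dots,\mathbf k_n)\prod_j\phi_{\mathbf k_j},\qquad\sum_j\mathbf k_j=0.$$
Here $\mathcal L_n$ is symmetric and $\mathcal L_2=\Pi$. By (2.2), $\mathcal L_n$ is a finite sum of integrals over one momentum of $n-1$ particle–hole denominators $(\lambda+i\omega)^{-1}$. Each denominator carries a partial sum of the $\mathbf k_j$. Set
$$\mathcal E=\frac12\int\log(1+u\Pi)-\frac18\iint WW\mathcal L_4+\frac1{48}\iiint uuu\,\mathcal L_6+\frac1{12}\iint WWW|\mathcal L_3|^2,\tag{2.3}$$
where the arguments of $\mathcal L_4$ and $\mathcal L_6$ come in pairs $\pm\mathbf k$.

**Theorem 2.1.**

*(a) On the $N$-particle space, $\inf\sigma(\mathcal K_h+\mathcal W)\le\Omega(\mathcal E+Cg^{3+c})$. Every ground state of definite momentum satisfies*
$$\mathsf S(k):=\Omega^{-1}\langle\rho_k^*\rho_k\rangle\lesssim(|k|+\eta)u_k^{-1/2}\qquad(0<|k|\le K).$$

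*(b) There is $\mu\in\mathbb R$ such that, on the subspace $\hat N\le\Omega^2$ of Fock space,*
$$\mathcal K_\varepsilon+\mathcal W-\mu(\hat N-N)\ge\Omega(\mathcal E-Cg^{3+c}).$$

We take $\mathsf T$ to be a large power of $1/g$. Expand fields as $\phi=\sum\phi_\alpha e_\alpha$ in the real orthonormal Fourier modes with $0<|k|\le K$ and $|\omega|\le\Lambda'$. Let $\|\cdot\|$ be the $L^2$ norm and $\|\psi\|_W^2=\sum|\psi_\alpha|^2/\bar W_\alpha$.

Let $\mathcal Z(\phi)$ be the $N$-particle trace of the time-ordered exponential of $-\int(\mathcal K_h+d\Gamma(i\phi))$. For a standard Gaussian vector $\xi$, put
$$Z(s)=\mathbb E\,\mathcal Z(\sqrt{su}\,\xi).$$
For $s\ge0$ we have $Z(s)\to\operatorname{Tr}e^{-\mathsf T(\mathcal K_h+s\mathcal W)}$ as $\Lambda'\to\infty$. This follows from the Feynman–Kac formula, expanded in the finite-rank operator $h-\varepsilon$, and Parseval's identity. Our estimates are uniform in $\Lambda'$, which we take large enough that the two sides differ by at most a factor $2$ for $s\le2$.

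**Lemma 2.2.** *Let $f$ be entire of exponential type on $\mathbb C^d$, and let $\mathsf B$ be a Brownian motion in $\mathbb R^d$. Let $b$ be a square-integrable adapted process in $\mathbb C^d$, and let $|\alpha|<\pi/4$ and $\kappa>0$. Then there is a real square-integrable adapted process $r$ such that $y=b+e^{-i\alpha}r$ satisfies*
$$\log|\mathbb Ef(\mathsf B_1)|\le\mathbb E\Big[\tfrac12\log\Big(\big|f\big(\mathsf B_1+\textstyle\int_0^1y\big)\big|^2+\kappa\Big)-\tfrac12\operatorname{Re}\int_0^1y\cdot y\Big].$$

**Proof.** Put $f_\sigma(\xi)=\mathbb Ef(\xi+\mathsf B_1-\mathsf B_\sigma)$ and $q=\bar f_\sigma\nabla f_\sigma/(|f_\sigma|^2+\kappa)$. Let $d\xi=d\mathsf B+y\,d\sigma$. By Itô's formula, the drift of
$$\tfrac12\log(|f_\sigma(\xi_\sigma)|^2+\kappa)-\tfrac12\operatorname{Re}\int_0^\sigma y\cdot y$$
is at least $\frac12|\operatorname{Im}(q-y)|^2-\frac12|\operatorname{Re}(q-y)|^2$. Choose $r$ so that $\operatorname{Re}y=\operatorname{Re}q$. We obtain a local submartingale.

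The logarithm grows at most linearly in $\xi$, and $\operatorname{Re}y\cdot y\ge c|r|^2-C|b|^2$. Stopping therefore gives a uniform bound on $\mathbb E\int|r|^2$. This excludes explosion and allows us to remove the stopping. □

## 3 Normal Form of the One-Body Evolution

### 3.1 Estimates on Fock Space

Let $\phi$ be a centered stationary complex Gaussian field. Its frequencies are bounded by $\Lambda$, a large power of $K$. Its covariance $\mathsf C(\mathbf k)=\mathbb E\phi_\alpha^2$ is $u$, $W$, their analogues for a complex coupling, or a combination of these. Thus $\mathsf C$ is radial in $k$ up to lattice errors.

We identify $L^2$ of the field with a bosonic Fock space, so that $\phi(\tau=0)=\phi^++\phi^-$. Stationary random operators become operators on $\ell^2\otimes\mathcal F$, and $\partial_\tau$ becomes the commutator with $i\hat\omega$, where $\hat\omega$ is the total boson frequency. All norms refer to subspaces with boundedly many bosons. For $t\ge0$ and $\omega_0\in\mathbb R$, put
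$$G=\big(i(\hat\omega-\omega_0)+h+t\operatorname{sgn}h\big)^{-1},\qquad\mathsf D=|G|^{-1},\qquad\mathsf I=\min(\mathsf D,1),\qquad\mathsf U=\max(\mathsf D,1)^{1/4}.$$
Then $\mathsf D=\mathsf I\mathsf U^4$. We write $\mathsf I_t,\mathsf U_t$ for the values at $\mathsf D=t+\eta$, and $O(x)$ for an operator of norm $\prec x$.

**Lemma 3.1.** *Suppose $\mathbb E|\phi_\alpha|^2\lesssim\bar c(k):=gv_k(1+\min(t,1)/|k|)$. There is a constant $\mu$, depending only on $\mathsf C$, such that $\phi^0:=\phi^-G\phi^+-\mu$ satisfies*
$$\phi^+=\mathsf I\mathsf U^3O(g^{1/2}),\qquad\phi^-=O(g^{1/2})\mathsf I\mathsf U^3,\qquad\phi^0=\mathsf I\mathsf U\,O(g)\,\mathsf U=\mathsf U\,O(g)\,\mathsf I\mathsf U.$$
*The same bounds hold after taking absolute values of all matrix elements.*

**Proof.** Integration over dyadic shells in $k$ gives, uniformly in $p$,
$$\int_k\bar c(k)\frac{\langle k\rangle+\langle p\rangle}{|h(p-k)|+t}\prec g,\qquad\int_k\frac{\bar c(k)}{\langle p-k\rangle}\prec g.\tag{3.1}$$
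Since $\int d\omega\,(\mathsf I\mathsf U^3)^{-2}\lesssim\langle p-k\rangle/(|h(p-k)|+t)$, the bounds on $\phi^\pm$ follow.

In $\phi^-G\phi^+$, suppose first that the annihilated boson $\mathbf q$ is not the created boson $\mathbf k$. For fixed spectators, the squared Hilbert–Schmidt norm of the weighted kernel is at most
$$\int_{\mathbf k}\int_{\mathbf q}\bar c(k)\bar c(q)\,(\mathsf I_k\mathsf U_k\mathsf U_q\mathsf D_{k+q})^{-2}.$$
The frequency integrals are
$$\prec\big(|h(p-k-q)|+t\big)^{-1}\Big(1+\frac1{|h(p-k)|+t}\Big).$$
Applying (3.1) first in $q$ and then in $k$ gives $g^2$. The other weighting is symmetric.

The remaining part is multiplication by
$$\Sigma_t(p,\omega')=\int_{\mathbf k}\mathsf C\,\big(i(\omega+\omega')+(h+t\operatorname{sgn}h)(p-k)\big)^{-1}.$$
Let $\mu=\Sigma_0(p,0)$ for $|p|=1$. We claim $|\Sigma_t-\mu|\prec gx$, where $x=\min(\mathsf D,\mathsf D^{1/2})$.

The region $|k|\le x$ contributes $\prec gx$ to each of the two terms. In the rest, replace both propagators by $\bar d/(|d|^2+\mathsf D^2)$, where $d=i(\omega+\omega')+\varepsilon(p-k)$. Then move $\omega'$ to $0$ and $p$ radially to the Fermi surface. By (3.1), these steps cost $\prec g\mathsf D/\langle x\rangle+g\,||p|-1|\lesssim gx$. □

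A *word* is a product $w=X_1GX_2\cdots GX_j$ of letters $\phi^\pm,\phi^0$ in which $\phi^-G\phi^+$ does not occur. Its degree $n$ counts $\phi^\pm$ once and $\phi^0$ twice. Grouping each $\phi^-G\phi^+$ with $\mu$ shows that the term of order $\zeta^n$ in $(G^{-1}+i\zeta\phi-\zeta^2\mu)^{-1}$ is a finite sum of terms $GwG$, up to phases.

**Lemma 3.2.** *Let $1_*$ be the projection onto $\mathsf D\le C(t+\eta)$, and let $|p,0\rangle$ contain no bosons. Then*
$$\frac{\|1_*w1_*\|}{t+\eta}\prec g^{n/2}\,\mathsf I_t^{-\lfloor n/4\rfloor}\mathsf U_t^{-n},$$
*and, for $n\ge4$,*
$$\int_B\int d\omega_0\,|\langle p,0|GwG|p,0\rangle|\prec g^{n/2}\,\mathsf I_t^{1-\lfloor n/4\rfloor}\mathsf U_t^{-n}.$$

**Proof.** Each propagator absorbs four powers of $\mathsf U$, and its two neighbours supply at most four. In total, a word supplies $n$ fewer than four per letter. This gives $\mathsf U_t^{-n}$.

Each propagator also needs one factor $\mathsf I$. The letter $\phi^+$ supplies it to the left, $\phi^-$ to the right, and $\phi^0$ to either side. Ignoring the letters $\phi^0$, one propagator is left unserved for each pair of neighbours $(\phi^+,\phi^-)$. It costs $\mathsf I_t^{-1}$. Each pair of neighbours $(\phi^-,\phi^+)$ encloses a letter $\phi^0$, so it accounts for degree at least $4$.

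For the first bound, read the word cyclically, with $(t+\eta)^{-1}$ as an additional propagator. The two kinds of pairs are then equally many. If a pair $(\phi^-,\phi^+)$ straddles the additional propagator without enclosing $\phi^0$, it supplies a spare factor $\mathsf I_t$.

For the second bound, a nonzero vacuum word that contains letters $\phi^\pm$ has one more pair $(\phi^-,\phi^+)$ than pairs $(\phi^+,\phi^-)$. The two outer propagators are integrable, up to a logarithm, against their weights $\mathsf U$. □

Define stationary random operators by $Y_0=1$, $Y_{-1}=0$ and
$$\dot Y_n+hY_n+(\operatorname{sgn}h)Y_n|h|=-i\phi Y_{n-1}+\mu Y_{n-2}.\tag{3.2}$$
Let $\mathsf p=\langle p\rangle^{1/2}$, and let $1_\le$ be the projection onto $|p|\le p_*$, where $p_*$ is a large power of $\Lambda$.

**Lemma 3.3.** *If $\mathbb E|\phi_\alpha|^2\lesssim u_\alpha$, then*
$$\sup_\tau\big(\|\mathsf pY_n1_\le\|+\|Y_n1_\le\mathsf p\|\big)\prec g^{n/2}\eta^{-\lfloor n/4\rfloor}.$$

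**Proof.** On Fock space, $Y_n$ is a sum of terms $Gw$ in which $t=|h|$ and $\omega_0=\hat\omega$ are evaluated in the initial state. Take absolute values of all kernels, and bound the diagonal part of $\phi^0$ by $g\mathsf I\mathsf U^2$. We show by induction on $n$ that $\mathsf UGw$, on inputs with $|h|\lesssim t$, obeys the stated bound.

Decompose according to the dyadic size $E$ of the smallest denominator, including those inside letters $\phi^0$, and according to its position. Cut the word there. On both sides of the cut we may replace $t$ by $E$.

To the right of the cut, the initial and final frequencies differ by $O(E)$. This part is therefore an almost orthogonal sum, over frequency intervals of length $E$, of operators $E^{-1}1_*w''1_*$. Lemma 3.2 bounds them.

To the left of the cut we may replace $\omega_0$ by the frequency at the cut. This gives a shorter word of the original type. There are only logarithmically many values of $E$ and $t$, so the induction closes.

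The outermost $\mathsf U$ dominates $\mathsf p$ in both the initial and the final state. Finally, for the finite random matrices $X$ in question, $\mathbb E\operatorname{tr}(X^*X)^r$ is at most $g^{-C}$ times the $2r$-th power of the Fock space bound. Take $r$ large. □

### 3.2 Block Diagonalization

We call $\phi=\phi_0+\phi'$ *admissible* if:

- $\phi_0$ is Gaussian as above, with $\mathbb E|\phi_{0,\alpha}|^2\lesssim u_\alpha$ and frequencies up to $\Lambda'$;
- $\phi'$ is a centered Gaussian polynomial, jointly stationary with $\phi_0$, and $\mathbb E\|\phi'\|_W^2\prec g^3\mathsf V$.

We put $(\epsilon,\epsilon')=(g^{2/5},g^{1/20})$. In the *small case* $\mathbb E\|\phi'\|^2\prec g^{3.9}\mathsf V$, we instead put $\epsilon=\epsilon'=g^{1/2}$.

Let $h'$ be defined like $h$, with the gap $\eta'=g^{31/20}$. Set
$$|||X|||^2=\int d\tau\sum_{i,j}\frac{|X_{ij}|^2}{|h'_i|+|h'_j|}.$$

**Proposition 3.4.** *Let $r\ge1$ satisfy $r\le g^{-1/100}$, or $r\le g^{-1/10}$ if $\phi'=0$. Outside an event of probability $O(g^M)$, there are periodic operators $S,Q$, holomorphic in $|\zeta|\le r$, such that*
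$$S^{-1}(\partial_\tau+h+i\zeta\phi)S=\partial_\tau+h+\zeta^2\mu+Q,\qquad[Q,P]=0.$$
*They satisfy*
$$\||h|^{-1/2}Q|h|^{-1/2}\|\prec r\epsilon',\qquad\|\mathsf p^{\pm1}(S-1)\mathsf p^{\mp1}\|\prec r\epsilon,$$
*and, simultaneously for all functions $\psi$,*
$$|||S^{-1}\psi S-\psi|||\prec r\epsilon\|\psi\|.\tag{3.3}$$

**Proof.** We write the bounds for $r=1$. They scale as stated, even on a slightly larger disc.

*Step 1.* Write the part of $\phi$ with $|\omega|>\Lambda$ as $\partial_\tau\theta$. For $\Lambda$ large, $\theta$ and twenty of its spatial derivatives are bounded by $K^{-10}$. Conjugation with $e^{-i\theta}$ replaces this part by $e^{i\theta}he^{-i\theta}-h$. That is a first-order differential operator with band-limited coefficients plus a smoothing operator, both negligibly small.

Split the rest of $\phi'$ as $\chi+\partial_\tau\vartheta$, where $\chi$ contains the frequencies $|\omega|\le m_0$. The form of $\bar W$ gives
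$$\|\phi'\|_\infty\prec g^{1.15},\qquad\|\chi\|_\infty\prec g^{3/2},\qquad\|\vartheta\|_\infty\prec g^{0.45}.\tag{3.4}$$
In the small case we only need $\|\phi'\|_\infty\prec g^{1.95}$.

*Step 2.* Let $Y=1+\sum_{1\le n\le n_0}\zeta^nY_n1_\le$, with $n_0$ large. By (3.2), the operator
$$\dot Y+[h,Y]+(i\zeta\phi_0-\zeta^2\mu)Y$$
consists of three parts:

- the diagonal blocks of $-2(Y-1)h$ with respect to $P$;
- a negligible truncation error;
- the term $(i\zeta\phi_0-\zeta^2\mu)(1-1_\le)$.

Conjugation with $Y$ thus gives $\partial_\tau+h+\zeta^2\mu+V$, where $V=i\zeta\phi'+V'$.

Decompose momentum space into dyadic shells of $h$, of sizes $h_i$ and with weights $\mathsf p_i$. Call two shells *near* if they are equal, or adjacent and of the same sign. Call them *far* otherwise. Let $\varkappa_{ij}=(1+\max(\mathsf p_i,\mathsf p_j)^2/p_*)^{-10}$.

Define $\|V\|_\sharp$ as the best constant in $\|V_{ij}\|\le\|V\|_\sharp\,h_j/\mathsf p_j$, with an additional factor $\varkappa_{ij}$ on far blocks. Lemma 3.3 and (3.4) give
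$$\|V'\|_\sharp\prec g^{1/2},\qquad\|\phi'\|_\sharp\lesssim\|\phi'\|_\infty/\eta\prec\epsilon'.$$

*Step 3.* On far blocks, $\partial_\tau+[h,\cdot]$ has a periodic inverse $\Gamma$, given by a convergent time integral. It satisfies $\|(\Gamma V)_{ij}\|\lesssim\|V_{ij}\|/\max(h_i,h_j)$. We solve
$$X=-\Gamma(V+VX-XQ)_{\rm far},\qquad Q=(V+VX-XQ)_{\rm near}.$$
Summing over the intermediate shell gives
$$\|V_1\,\Gamma V_2\|_\sharp+\|(\Gamma V_2)(V_1)_{\rm near}\|_\sharp\prec\|V_1\|_\sharp\|V_2\|_\sharp.$$
The system is therefore a contraction, and $\|Q\|_\sharp\prec\epsilon'$. Put $S=e^{-i\theta}Y(1+X)$.

Let $\|X\|_\flat=\sup_{i,j}\|X_{ij}\|\max(\mathsf p_i,\mathsf p_j)/\varkappa_{ij}$. Then $\|\Gamma V\|_\flat\lesssim\|V\|_\sharp$. Since $\Gamma\partial_\tau\vartheta=\vartheta-\Gamma[h,\vartheta]$ on far blocks, (3.4) gives the better bound $\|\Gamma\phi'\|_\flat\prec\epsilon$. The terms $\Gamma(\phi'X)$ and $\Gamma(XQ)$ are $\prec\epsilon'\|X\|_\flat$. Hence $\|X\|_\flat\prec\epsilon$, and the bound on $S$ follows.

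*Step 4.* Let $\mathsf A=(Y(1+X))^{-1}-1$. Then $\|\mathsf A\|_\flat\prec\epsilon$, so the spatial average of
$$\varrho(x)=\||h'|^{-1/2}\mathsf A\delta_x\|^2$$
is $\prec\epsilon^2$. Up to any power of $g$, $\mathsf A$ equals a Taylor polynomial in $\zeta$. The coefficients of that polynomial are stationary Gaussian polynomials, so $\sup\varrho\prec\epsilon^2$. The same holds for $(Y(1+X)-1)^*$.

Finally, $|||\mathsf A\psi O|||^2\le\|O\|^2\int|\psi|^2\varrho$ for any bounded $O$, and $\theta$ commutes with $\psi$. This proves (3.3). □

It follows that $F(\zeta\phi)=-\int\operatorname{tr}P(\zeta^2\mu+Q)$. By Cauchy's estimates, $F$ and its derivatives agree at $\phi$, up to any power of $g$, with those of a Taylor polynomial of high degree. **From now on $F$ denotes this polynomial**, and $F_*=F-F_2$. The construction also shows that frequencies above $\Lambda$ change $F$ by a negligible amount.

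**Proposition 3.5.** *Outside an event of probability $O(g^M)$, every real $\psi$ satisfies*
$$\log|\mathcal Z(\phi+\psi)|\le\operatorname{Re}\big(F(\phi)+\nabla F(\phi)\cdot\psi\big)+g^{3/4}\|\psi\|^2+2.\tag{3.5}$$
*Suppose that we are in the small case and $\mathsf C$ is real. Then (3.5) also holds, with an additional term $Cg^{3.1}\mathsf V$, for the trace over $\hat N\le\Omega^2$ formed with $\mathcal K_\varepsilon-\mu(\hat N-N)$.*

**Proof.** Conjugate with the second quantization of $S$, which does not change the trace. With $\tilde\psi=S^{-1}\psi S$, we have $\nabla F\cdot\psi=-i\int\operatorname{tr}P\tilde\psi$.

The one-body density matrix $\gamma$ of any state satisfies $\operatorname{tr}|h'|(\gamma-P)^2\le\langle\mathcal K_{h'}\rangle$. So for Hermitian $X$,
$$\int\big(d\Gamma(X)-\operatorname{tr}PX\big)\ge-\tfrac14\int\mathcal K_{h'}-C|||X|||^2,$$
in the sense that the corresponding inequality holds at each time.

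Apply this to the Hermitian part of $i\tilde\psi$, which is that of $i(\tilde\psi-\psi)$. The operator $Q$ is block diagonal and form-bounded by $\epsilon'|h|$. Hence the Hermitian part of the generator is at least $\frac12\mathcal K_h$ plus an explicit constant. Hölder's inequality for traces, (3.3), and $\operatorname{Tr}e^{-\mathsf T\mathcal K_h/2}\le2$ give (3.5).

For the second claim there is an additional term $-S^{-1}(h-\varepsilon)S$. It differs from $\varepsilon-h$ by an operator with $|||\cdot|||^2\prec\eta^2\epsilon^2\mathsf V$.

The trace of this difference against $P$ is $\prec\eta^2\epsilon^2\Omega$. Indeed, $\|h-\varepsilon\|_1\lesssim\eta^2\Omega$, and the diagonal blocks of $SPS^{-1}-P$ are quadratic in that operator.

Finally, $Q$ is small relative to $|h'|$ because $\epsilon'\eta\ll\eta'$, and $\mathcal K_\varepsilon\ge\mathcal K_{h'}-C\eta'^2\Omega$. □

**Proposition 3.6.** *The Hessian $H$ of $F_*$ at an admissible field satisfies*
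$$|H(\psi,\psi')|\prec g^{1/20}\|\psi\|_W\|\psi'\|_W.$$
*In the small case also $|H(\psi,\psi')|\prec g^{1/2}\|\psi\|\|\psi'\|$. Moreover,*
$$\mathbb E\sum_\alpha u_\alpha|\partial_\alpha F_*(\phi_0)|^2\prec g^3\mathsf V,\qquad\mathbb E\sum_\alpha u_\alpha|\partial_\alpha(F_*-F_3)(\phi_0)|^2\prec g^{3.2}\mathsf V.\tag{3.6}$$

**Proof.** Apply (2.2) in the conjugated frame. The second derivative of $F$ is the symmetrization of
$$-\int\operatorname{tr}\tilde\psi_{-+}\big(\partial_\tau+[h+Q,\cdot]\big)^{-1}\tilde\psi'_{+-}.$$
Let $\lambda$ denote multiplication by the particle–hole energy. Then $[Q,\cdot]$ is form-bounded by $\epsilon'\lambda$. Also
$$\|\lambda^{1/2}(\partial_\tau+\lambda)^{-1}\psi_{+-}\|_2^2\lesssim\|\psi\|_\Pi^2:=\sum_\alpha\Pi_\alpha|\psi_\alpha|^2.$$
Together with (3.3), this gives
$$|H(\psi,\psi')|\prec\epsilon'\|\psi\|_\Pi\|\psi'\|_\Pi+\epsilon\big(\|\psi\|_\Pi\|\psi'\|+\|\psi\|\|\psi'\|_\Pi\big)+\epsilon^2\|\psi\|\|\psi'\|.$$
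The first two claims follow, since $\|\psi\|_\Pi\lesssim\|\psi\|_W$ and $\|\psi\|\le g^{-7/20}\|\psi\|_W$.

Now take $\phi'=0$, and let one argument be an operator $Xe^{i\omega\tau}$. One index of a particle–hole block is always a hole, and $\operatorname{tr}P|h|^{-1}\prec\Omega$. The same argument then gives
$$|H(Xe^{i\omega\tau},\psi)|\prec\epsilon\,\mathsf V^{1/2}\|\mathsf p^{-1}X\mathsf p^{-1}\|\,\|\psi\|.$$
For $X=e^{ikx}$ the weighted norm is $O(\langle k\rangle^{-1/2})$. By gauge invariance we may also replace $i\omega e^{ikx}$ by $-[h,e^{ikx}]$, whose weighted norm is $O(|k|\langle k\rangle^{1/2}+\eta)$. Therefore
$$\|He_\alpha\|^2\prec\frac{\epsilon^2}{\langle k\rangle}\min\Big(1,\frac{(|k|\langle k\rangle+\eta)^2}{\omega^2}\Big).$$

The gradient has mean zero by translation invariance. We use the Gaussian Poincaré inequality and order each pair of modes by $|k|$. The first sum in (3.6) is then at most
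$$C\sum_\alpha u_\alpha\,gv_k\,\mathbb E\|He_\alpha\|^2\prec\epsilon^2\mathsf V\int_ku_k\,gv_k\,(|k|+\eta)\prec\epsilon^2g^2\mathsf V.$$
For $F_*-F_3$, Cauchy's estimate on $|\zeta|=g^{-1/10}$ replaces $\epsilon=g^{1/2}$ by $g^{3/5}$. □

## 4 Lower and Upper Bounds

In this section we prove Theorem 2.1.

### 4.1 Choice of the Drift

Let $0<|s|\le2$ and $|\arg s|\le\pi/3$. Let $R$ be a centered stationary polynomial in $\mathsf B$ with $\mathbb E\sum\bar W|R|^2\prec g^3\mathsf V$. Mode by mode, define
$$\phi_0=\int_0^1\frac{\sqrt{su}\,d\mathsf B_\sigma}{1+(1-\sigma)su\Pi},\qquad\phi'=\int_0^1W_\sigma\,d\mathbb E[R|\mathcal F_\sigma],\qquad W_\sigma=\frac{(1-\sigma)su}{1+(1-\sigma)su\Pi}.$$
Then $\phi_0$ has covariance $W_0$, and $|W_\sigma|\lesssim\bar W$. By Itô's isometry, $\phi=\phi_0+\phi'$ is admissible.

Put $b_\sigma=\sqrt{su}\,\mathbb E[R-\Pi\phi|\mathcal F_\sigma]$. Comparing martingale increments shows that $\phi=\sqrt{su}\,(\mathsf B_1+\int b)$. Let
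$$\Phi[R]=\mathbb E\Big[F(\phi)-\frac12\int_0^1b\cdot b\Big].$$

**Proposition 4.1.** *We have*
$$\log|Z(s)|\le\operatorname{Re}\Phi[R]+C\,\mathbb E\sum_\alpha u_\alpha|\partial_\alpha F_*(\phi)-R_\alpha|^2+C.$$

**Proof.** Apply Lemma 2.2 with $\alpha=\frac12\arg s$. The field becomes $\phi+\psi$, where $\psi=\sqrt{|s|u}\int r$ is real. The cost of $r$ includes $\frac14\int|r|^2\ge\frac18g^{7/10}\|\psi\|^2$, which absorbs the quadratic term in (3.5).

The terms linear in $r$ combine to
$$\operatorname{Re}\,\mathbb E\int e^{-i\alpha}\sqrt{su}\,\big(\nabla F_*(\phi)-R\big)\cdot r.$$
We bound this by Cauchy–Schwarz, using the rest of the cost.

On the exceptional event, remove the high frequencies of $\phi_0$ as in Step 1 of Proposition 3.4. Then $\log|\mathcal Z(\phi+\psi)|$ is bounded by a variable that does not depend on $\psi$ and has moments of polynomial size. So this event is negligible.

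The right side of (3.5) is bounded below by an integrable variable that does not depend on $r$. We may therefore let $\kappa\to0$. □

**Proposition 4.2.** *Let $s=1$, and suppose $\mathbb E\sum\bar W|R-\nabla F_3(\phi_0)|^2\lesssim g^{3+c}\mathsf V$. Then $\Phi[R]=-\mathsf V(\mathcal E+O(g^{3+c}))$.*

**Proof.** The quadratic functional $\mathbb E[F_2-\frac12\int b\cdot b]$ is stationary at the drift with $R=0$. Its value there is $-\frac12\sum\log(1+u\Pi)$. Expand around this drift and use Proposition 3.6:
$$\Phi[R]=-\frac12\sum\log(1+u\Pi)+\mathbb EF_*(\phi_0)+\mathbb E\Big(\nabla F_*(\phi_0)-\frac12R\Big)\cdot\phi'+O(g^{3+c}\mathsf V).$$

By (3.6) we may replace both $\nabla F_*$ and $R$ by $\nabla F_3$ in the third term. The covariance revealed by time $\sigma$ is $W-W_\sigma$. For three modes,
$$\sum_j\int W^{(j)}_\sigma\,d\prod_{l\ne j}\big(W^{(l)}-W^{(l)}_\sigma\big)=W^{(1)}W^{(2)}W^{(3)}.$$
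So the third term equals $\frac12\mathbb EF_3^2$, which gives the last term of (2.3). The quartic term $\mathbb EF_4$ gives the second.

It remains to treat $\mathbb EF_n$ for even $n\ge6$. Replace $h$ by $h+t\operatorname{sgn}h$. Then $F_n\to0$ as $t\to\infty$, and $\partial_tF$ is, up to a constant factor, the integrated number of holes. That number is a frequency integral of the Green function, and it does not change when $\zeta^2\mu$ is subtracted. Lemma 3.2 gives
$$|\partial_t\mathbb EF_n|\prec\mathsf V\,g^{n/2}\,\mathsf I_t^{1-\lfloor n/4\rfloor}\mathsf U_t^{-n}.$$
Integrating over $t$ gives $\mathbb EF_n\prec g^4\mathsf V$ for $n\ge8$.

For $n=6$, use the covariance $u+\xi(W-u)$. Since $\tilde w\le\sqrt g/|k|$, it satisfies the hypothesis of Lemma 3.1 for $|\xi|\le\max(1,\min(t,1)/\sqrt g)$. By Cauchy's estimate in $\xi$, replacing $W$ by $u$ costs
$$\prec g^3\mathsf V\int_0^\infty\min(1,\sqrt g/\mathsf I_t)\,\mathsf U_t^{-6}\,dt\prec g^{7/2}\mathsf V.\qquad\square$$

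### 4.2 Proof of Theorem 2.1(b)

Take $s=1$ and $R=1_{|k|\ge g^{1/100}}\nabla F_3(\phi_0)$. By (3.6) we are in the small case. Lemma 5.2 below, whose proof is independent, shows that the omitted part of $\nabla F_3$ contributes $O(g^{3+c}\mathsf V)$ to $\mathbb E\sum u|\cdot|^2$.

By Proposition 3.6, the residual in Proposition 4.1 is therefore $O(g^{3+c}\mathsf V)$. Repeat the proof of that proposition with the second part of Proposition 3.5, and apply Proposition 4.2. This gives
$$\operatorname{Tr}e^{-\mathsf T(\mathcal K_\varepsilon+\mathcal W-\mu(\hat N-N))}\le\exp\big(-\mathsf V(\mathcal E-Cg^{3+c})\big),$$
which implies the claim. □

### 4.3 Proof of Theorem 2.1(a)

Iterate $R\mapsto\nabla F_*(\phi_0+\phi')$, starting from $R=0$. By Proposition 3.6 all iterates are admissible, and successive differences shrink by a factor $\prec g^{1/20}$. After finitely many steps the residual in Proposition 4.1 is bounded.

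We obtain a function $\Phi(s)$, holomorphic in the sector, such that
$$w(s):=C+\operatorname{Re}\Phi(s)-\log|Z(s)|\ge0.$$
The function $w$ is superharmonic.

The estimates defining $\Phi$ also hold on the full disc $|s|\le g$. There $\Phi$ is holomorphic, because it is even in $\sqrt s$. Throughout, $|\Phi|\le\mathsf Tg^{-C}$, with $C$ independent of $\mathsf T$.

Fix $M$, and take $\mathsf T\ge g^{-M}$ and $s_0=g^{M/2}$. Up to a negligible error, $\Phi'(0)=-\mathsf T\langle\mathcal W\rangle_{\rm FS}$. Using the Fermi state to bound the trace from below gives
$$w(s_0)\le\mathsf Tg^{M-C}.$$
Seen from $s_0$, the segment $I=[1,1+g^{M/8}]$ has harmonic measure $\gtrsim s_0^{3/2}|I|$ in the slit sector. To see this, map $s\mapsto s^{3/2}$ onto a half-disc. By the minimum principle,
$$\inf_Iw\le\mathsf Tg^{M/8-C}.$$

The energy increases with $s$, and $\Phi/\mathsf T$ is Lipschitz with constant $g^{-C}$. Since $M$ is arbitrary, the ground state energy $E$ of $\mathcal K_h+\mathcal W$ satisfies
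$$|E+\Phi(1)/\mathsf T|\le g^{M'}\tag{4.1}$$
for any prescribed $M'$. Proposition 4.2 now gives the energy bound.

For the structure factor, let $X=\operatorname{Re}\rho_k$. Replace $X$ by $X-a$ in $\mathcal W$, with $a$ real. This multiplies $\mathcal Z$ by $e^{i\ell(\phi)}$, where $\ell$ is a real linear functional. The modulus of this factor does not depend on $\psi$, and $\mathbb E\phi=0$. So Proposition 4.1 is unchanged.

Combining this with (4.1) and optimizing over $a$ gives, in every state,
$$\frac{u_k}\Omega\langle X\rangle^2\le\langle\mathcal K_h+\mathcal W-E\rangle+2g^{M'}.$$

Let $\Psi$ be a ground state of definite momentum, and let $x^2=\langle X^2\rangle_\Psi$. The odd moments of $X$ in $\Psi$ vanish. The state $(1+X/x)\Psi/\sqrt2$ has $\langle X\rangle=x$, and its excess energy is
$$\frac1{4x^2}\langle[X,[\mathcal K_h,X]]\rangle_\Psi\lesssim\frac{\Omega(k^2+\eta^2)}{x^2}.$$
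Hence $x^2\lesssim\Omega(|k|+\eta)u_k^{-1/2}$. The same holds for $\operatorname{Im}\rho_k$. □

## 5 Evaluation of the Loops

We now compare (2.3) with its unregularized counterpart. We write $\Pi_h$ for the polarization used so far.

**Theorem 5.1.** *We have*
$$\mathcal E-\frac12\int_{|k|\le K}gv\,\Pi=e_{\rm ring}(g)+g^2e_{2x}+g^3(e_{3x}+e_\triangle)+O(g^{3+c}).$$

The main input is a form of loop cancellation, compare [NM]. Suppose all $|k_j|\le\kappa\le1$, and all proper partial sums with nonzero momentum have frequency at least $\omega_*$ in modulus. Then
$$|\mathcal L_n|\lesssim(\kappa^2+\eta)\,\kappa\,\omega_*^{-n}\qquad(n=3,4).\tag{5.1}$$
For the dispersion $\varepsilon$, the term $\eta$ is absent.

To prove this, let $\gamma=\sum\gamma_n$ be the projection determined by (2.2). It satisfies $\dot\gamma+[h+\mathcal V,\gamma]=0$. Let $\dot y+[h,y]=\mathcal V$. Then
$$nF_n=-\int\operatorname{tr}\mathcal V\gamma_{n-1}=-\int\operatorname{tr}[y,\mathcal V]\gamma_{n-2}.$$
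The entries of $[y,\mathcal V]$ are differences of two denominators, so they are $O((\kappa^2+\eta)\omega_*^{-2})$. The entries of $\gamma_{n-2}$ are $O(\omega_*^{2-n})$ and lie within $C\kappa$ of the Fermi surface. This gives (5.1).

### 5.1 The Triangles

Let $\mathcal L_3$ be formed with $\varepsilon$, and let $\mathbf k_3=-\mathbf k_1-\mathbf k_2$. Define
$$e_\triangle=\frac1{12}\int_{\mathbf k_1}\int_{\mathbf k_2}v_{k_1}v_{k_2}v_{k_3}|\mathcal L_3|^2.\tag{5.2}$$

**Lemma 5.2.** *The integral (5.2) converges, and the region $\min_j|k_j|\le\kappa$ contributes $O(\kappa^c)$. With $h$ and $u$ in place of $\varepsilon$ and $gv$, this region contributes $O(g^3(\kappa^c+g^c))$.*

**Proof.** Each term of $\mathcal L_3$ has two denominators. By Cauchy–Schwarz and (2.1),
$$\iint|\mathcal L_3|^2\,d\omega_1d\omega_2\lesssim\sum_{i<j}\langle k_i\rangle^{-2}\langle k_j\rangle^{-2}.$$
So each dyadic scale $\max|k_j|\sim x\le1$ contributes $O(1)$, and large scales are summable. The part where $\min|k_j|\le\sigma x$ contributes $O(\sigma)$.

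Restrict to $\min|k_j|\ge x^{1+c}$. By (2.1), the region where some $|\omega_j|$ lies outside $[\sigma x,x/\sigma]$ contributes $O(\sigma^{1/2}x^{-c})$. By (5.1), the rest contributes $O(\sigma^{-C}(x+\eta/x)^2)$.

Choosing $\sigma$ as a small power of $x$ gives $O(x^c)$ per scale. With $h$ this applies for $x\ge m$. For $x\le m$ we gain instead from the bound $u\le g^{-7/10}$. □

Where $\min|k_j|\ge g^{1/3}$, we have $W=gv(1+O(g^{1/3}))$ up to the harmless cutoff $K$, and the gap changes the integral by $O(g^c)$. So the last term of (2.3) is $g^3e_\triangle+O(g^{3+c})$.

### 5.2 One Loop with Unscreened Lines

Consider particles $p,p'$ and holes $q,q'$ with $p+p'=q+q'$. Let $\Delta$ be the sum of the four energies $|\varepsilon|$, and put
$$\mathsf t=v_{p-q}/\Delta,\qquad\mathsf t^x=v_{p-q'}/\Delta.$$
Let $\mathsf M$ be the sum of the following operators on functions of the four momenta:

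- for each momentum $r$, multiplication by $|\sigma(r)-\sigma_F|$, where $\sigma=1_B*v$ and $\sigma_F$ is its value on $\partial B$;
- for each of the six pairs, scattering by a momentum $l$ with weight $\pm v_l$, the sign being $+$ for two particles or two holes.

Define
$$e_{2x}=\frac\nu2\int\Delta\,\mathsf t\,\mathsf t^x,\qquad e_{3x}=\nu\int_{p,q}v_{p-q}\Big(\int_{p'}\mathsf t^x\Big)^2-\frac\nu2\int\mathsf t^x\,\mathsf M\mathsf t.\tag{5.3}$$
These are the terms linear in $\nu$ of the second- and third-order Rayleigh–Schrödinger coefficients.

Each loop carries one factor $\nu$. So in the gapped finite system, $-\frac18\iint uu\mathcal L_4$ and $\frac1{48}\iiint uuu\mathcal L_6$ are given by (5.3) with $u,h$ in place of $v,\varepsilon$.

Polar coordinates give
$$\sup_p\int_l\frac{v_l}{|\varepsilon(p-l)|+x}\lesssim\log^2(2+1/x).$$
Also $v_lv_{k+l}\lesssim v_k(v_l+v_{k+l})$, and $\sigma$ is log-Lipschitz. Hence $|\mathsf M\mathsf t|$ is at most $v_{p-q}$ times squared logarithms of the four energies.

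Next, the integral of $\mathsf t^x$ over $p,p'$ at fixed $k=p-q$ is $O(\min(|k|,|k|^{-2}))$, up to logarithms. So (5.3) converges absolutely, and each singular region contributes a power of its size.

The regularization therefore changes $g^3e_{3x}$ by $O(g^{3+c})$. It changes $g^2e_{2x}$ by $\prec g^2(\eta+m^2)$.

### 5.3 Rings

For $|k|\le m$ we have $\int\log(1+gv\Pi)\lesssim\sqrt g\,m^3=g^{3.05}$. For $|k|\ge m$, removing the gap costs
$$\int_ku\tilde w\int_{L_k}\frac{|\lambda_h-\lambda|}\lambda\prec g\eta^2.$$
The first term of (2.3) thus gives the first term of $e_{\rm ring}$.

In the second term of (2.3), write $W=u-(u-W)$. We have already treated the part with two factors $u$.

**One screened line.** Contracting two legs of $\mathcal L_4$ with $u$ gives the second variation of the exchange energy along $\gamma$. The first-order part of $\gamma$ has entries $-\mathsf n_pf_p\mathcal V$, and its second-order diagonal follows from $\gamma^2=\gamma$. One obtains the classical formula [Du]: $\frac12\int_{\mathbf k'}u_{k'}\mathcal L_4$ is $\Xi$ with $u,h$ in place of $v,\varepsilon$. The cross term is therefore $\frac12\int(u-W)\Xi[u,h]$.

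Note that
$$(f_p-f_r)^2=4\big(k\cdot(p-r)\big)^2f_p^2f_r^2.\tag{5.4}$$
This cancels the singularity of $v_{p-r}$. By (2.1), $\int|\Xi|\,d\omega\lesssim|k|$ for $|k|\le3$, and this integral decays for large $k$. With the gap there is an additional term $\prec\eta$.

So the region $|k|\le g^{2/3}$ contributes $\prec g^{10/3}$. Elsewhere the regularization gives a relative error $g^c$ on a term of size $\prec g^3$. This yields the second term of $e_{\rm ring}$.

**Two screened lines.** It remains to show that $\iint(u-W)(u'-W')\mathcal L_4=O(g^{3+c})$. We use $u-W\lesssim u\min(1,u\Pi)$.

Each term of $\mathcal L_4$ has three denominators. Up to signs they carry $\mathbf k$, $\mathbf k'$ or $\mathbf k\pm\mathbf k'$, and at most two carry the same one. Integrate over the frequencies, using Young's inequality when all three differ. Then apply Hölder's inequality and (2.1). The result is $\prec u\tilde w\,u'\tilde w'$.

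We have $\int_ku\tilde w\lesssim g^{3/2}$, with power tails on both sides of $|k|=\sqrt g$. Up to $O(g^{3+c'})$, we may therefore assume that:

- all momenta and frequencies are at most $g^{1/2-c}$;
- $|k|$, $|k'|$ and $|k\pm k'|$ are at least $g^{1/2+c}$.

Here $c$ is as small as we like.

In this region, Hölder's inequality bounds each term of $\mathcal L_4$ by $g^{-1/2-c}\prod_j|\omega^{(j)}|^{-1/3}$. Suppose one of $\omega,\omega',\omega\pm\omega'$ is smaller than $\omega_*=g^{3/5}$ in modulus. This part contributes $\prec g^{3+1/30-Cc}$. On the rest, (5.1) gives a contribution $O(g^{3+1/10-Cc})$.

This proves Theorem 5.1. □

### 5.4 The Coefficients

Write $\Pi_k(y)=\Pi(k,2|k|y)$ and $\Xi_k(y)=\Xi(k,2|k|y)$, regarding $k$ as a scalar. Then
$$\Pi_k(y)=\frac\nu{8\pi^2k}\int_{-1}^1\frac{(1-x^2)(x+k/2)}{(x+k/2)^2+y^2}\,dx=\Pi_0+k^2\Pi'+O\big(k^4(1+y)^{-6}\big)\qquad(k\le1),$$
where
$$\Pi_0=\frac\nu{4\pi^2}\Big(1-y\arctan\frac1y\Big),\qquad\Pi'=-\frac\nu{48\pi^2(1+y^2)^2}.$$

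By (5.4) and (2.1), $|\Xi_k(y)|\lesssim\log^2(1+y^{-2})$ for $k\le1$. Outside $y\le k^c$ and $|p-r|\le k^c$, the integrand in (1.2) can be linearized at the Fermi surface. Averaging over the azimuth gives $\int_0^\infty|\Xi_k-\Xi_0|\,dy\lesssim k^c$, where
$$\Xi_0=\frac\nu{256\pi^4}\int_{-1}^1\int_{-1}^1\frac{xx'|x-x'|}{(x+iy)^2(x'+iy)^2}\,dx\,dx'.$$

In these variables,
$$e_{\rm ring}=\frac1{2\pi^3}\int_0^\infty dy\int_0^\infty k^3dk\Big[\mathsf F\Big(\frac{g\Pi_k}{k^2}\Big)+\frac{g^3\Pi_k\Xi_k}{k^2(k^2+g\Pi_k)}\Big].$$
We use the two identities
$$\int_0^\infty k^3\Big[\mathsf F\Big(\frac x{k^2}\Big)+\frac{x^2}{2k^4}1_{k\ge1}\Big]dk=\frac{x^2}4\Big(\log x-\frac12\Big),\qquad\int_0^1\frac{k\,dk}{k^2+x}=\frac12\log\Big(1+\frac1x\Big).$$
Subtract the first integrand at $x=g\Pi_0$. For $k\le1$, also subtract $g^3J/(k^2(k^2+g\Pi_0))$, where $J=\Pi_0^2\Pi'+\Pi_0\Xi_0$. What remains can be expanded to order $g^3$, with error $O(g^{3+c})$. This gives the second formula of Theorem 1.1, with
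$$\begin{aligned}
c_1&=\frac1{8\pi^3}\int_0^\infty\Pi_0^2\,dy,\qquad c_3=-\frac1{4\pi^3}\int_0^\infty J\,dy,\\
c_2&=e_{2x}+\frac1{8\pi^3}\int_0^\infty\Big[\Pi_0^2\Big(\log\Pi_0-\frac12\Big)-2\int_0^\infty\big(\Pi_k^2-\Pi_0^21_{k\le1}\big)\frac{dk}k\Big]dy,\\
c_4&=e_{3x}+e_\triangle+\frac1{2\pi^3}\int_0^\infty\Big[-\frac J2\log\Pi_0+\int_0^\infty\Big(\frac{\Pi_k^3-\Pi_0^3}{3k^2}+\Pi_k\Xi_k-J1_{k\le1}\Big)\frac{dk}k\Big]dy.
\end{aligned}\tag{5.5}$$

## 6 Conclusion of the Proof

### 6.1 Proof of Theorem 1.2

The part of the potential with $|k|>K$ has $L^2$ norm $O(K^{-1/2})$. By Sobolev's inequality, the relevant ground states with $\hat N\le\Omega^2$ have kinetic energy at most $\Omega^{12}$. This part therefore changes energies by $O(\Omega^{-1})$.

Without it, the Hamiltonian on the $N$-particle space is
$$\sum_{p\in B}p^2+\mathcal K_\varepsilon+\frac1{2\Omega}\sum_{0<|k|\le K}gv_k(\rho_k^*\rho_k-N).$$
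Since $u\le gv$, Theorems 2.1(b) and 5.1 give the lower bound.

For the upper bound use the state of Theorem 2.1(a), together with $\mathcal K_\varepsilon\le\mathcal K_h$. The omitted interaction per volume is at most
$$\int_{|k|\le m}gv_k\,\mathsf S(k)\lesssim gm_0^2+g^{27/20}m^2\lesssim g^{3.05}.\qquad\square$$

### 6.2 Proof of Theorem 1.1

Take $L$ to be a fixed large power of $1/g$. Let $\varphi\ge0$ be a radial probability density, with $\hat\varphi\ge0$ smooth and supported in the unit ball. Split the Coulomb potential as $v_1+v_2$, where $\hat v_2=gv_k\hat\varphi(k/\kappa)$. By Newton's theorem $v_1\ge0$, and $v_1$ decays rapidly on the scale $1/\kappa$. Also $v_2(0)\lesssim\kappa$.

**Upper bound.** We use Robinson's localization [R]. Let $\Psi$ be the state of Section 6.1. It is translation invariant, and $\mathsf S(k)\lesssim g^{-1}(1+k^2)$ for all $k$.

Choose a product cutoff $\chi$ with $\sum_n\chi^2(\cdot+nL)=1$ and transition width $w=L^{-1/3}$. Multiplication by $\chi$ maps the torus isometrically into a cube of side $L+2w$. It raises the kinetic energy per volume by $O(L^{-2/3})$. Place independent copies side by side in a neutralizing background.

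In each cube the mean charge is the divergence of a field of size $O(w)$ supported in that cube. Its Coulomb energy per volume is therefore $O(w^2)$.

It remains to compare the fluctuation energy of one copy with that on the torus. The former is $\frac12\iint\chi^2\chi^2(v_1+v_2)(\rho_2-\rho^2)$, where $\rho_2$ is the pair density. Take $\kappa=L^{-1/10}$.

- Since $v_1\rho_2\ge0$, the $v_1$ part exceeds its periodic value by at most $O(\kappa^{-3}/L)$ per volume.
- The $v_2$ part is at most $Cg^{-1}\kappa$ per volume, by the bound on $\mathsf S$.
- On the torus, the $v_2$ part is at least $-C\kappa$ per volume.

The density of the resulting state is $\rho(1+O(1/L))$, which we correct by scaling. Hence $e(g)\le e_{\rm app}(g)+Cg^{3+\delta}$.

**Lower bound.** Take $\kappa=g^3$. By positivity, dropping $v_2$ from the energy in a large cube $\Lambda$ costs $O(g^3v_2(0)/\kappa\cdot g^{-3}\kappa)=O(v_2(0))=O(g^4)$ per volume.

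Let $H_1$ be the torus Hamiltonian with the periodization of $v_1$ and background $\rho$. We have $\hat v_1\ge u$. Theorems 2.1(b) and 5.1 give
$$H_1\ge\Omega\big(e_{\rm app}-Cg^{3+\delta}\big)+\mu'(\hat N-N)\tag{6.1}$$
for $\hat N\le\Omega^2$. Testing the inequality of Theorem 2.1(b) with the vacuum and with a Slater determinant of $2N$ particles shows that $|\mu'|\le C$. For $\hat N>\Omega^2$, (6.1) follows from the zero mode of $v_1$ and Onsager's bound.

Now use the sliding method [CLY]. Let $0\le\chi\le1$ be supported in a cube of side $L-2\sqrt L$ and equal to one on the concentric cube of side $L-4\sqrt L$. Localize the ground state in $\Lambda$ with the translates $\chi_z$, in the Fock space sense [L]. Apply (6.1) to each localized state, and integrate over $z$ with the weight $1/\int\chi^2$.

- The kinetic energy increases by $O(L^{-3/2})$ per volume.
- The pair potential becomes at most $v_1+L^{-100}1_{|x|\le2L}$. The second term is negligible, because the Coulomb energy bounds the second moment of the number of particles per unit cube by $C/g$ on average.
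- The background terms and the term with $\mu'$ produce errors of at most $g^{-C}L^{-1/2}$ per volume, plus $o(1)$ as $\Lambda$ grows. Here $C$ is absolute.

Thus $e(g)\ge e_{\rm app}(g)-Cg^{3+\delta}$. Together with Section 5.4, this proves Theorem 1.1. □
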